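\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\LOCC}{\mathrm{LOCC}}
\newcommand{\SEP}{\mathrm{SEP}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}
\title{Pseudotranscripts and a Gap Between LOCC and Separable\\ Distillation of Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Local operations with classical communication (LOCC) are usually studied through a relaxation, the separable operations, which keeps the product form of a protocol and forgets the interaction. The two classes are known to differ. We show that the difference is substantial in two basic tasks.

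1. It survives in the limit of many copies. We give a bipartite state from which a separable operation extracts exactly one ebit per copy, while LOCC, with any number of rounds, distills at most $0.89$ ebits per copy. At higher rates the fidelity decays exponentially.

2. It is unbounded for state discrimination. We give two states on $\mathbb C^d\otimes\mathbb C^d$ that a measurement in a product basis distinguishes perfectly, while every LOCC measurement has bias $O(\log^4 d/\sqrt d)$. This is optimal up to the logarithmic factor.

Both results use the view of a tiling as a ``pseudotranscript,'' introduced by Prabhakaran and Prabhakaran in communication complexity. We choose tiles that a pseudotranscript can identify without revealing anything else, and that no protocol can identify in this way.
\end{abstract}

\section{Introduction}

What two distant parties can do with a shared quantum state is determined by the class LOCC. This class is hard to work with, because its protocols can have any number of rounds. A standard remedy, used for entanglement distillation by Rains~\cite{Rai97,Rai99}, is to pass to the class SEP of all operations whose Kraus operators are tensor products. Bennett et al.~\cite{BDF99} discovered that SEP is strictly larger than LOCC. This leaves the question of how much is lost by the relaxation.

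We consider two forms of this question. Is the distillable entanglement of a bipartite state the same under LOCC and under SEP? Do the two classes distinguish states equally well, up to a constant factor? As far as we know, both have been open. The separations known to us are constant-factor gaps in tasks with a fixed number of copies. The first question has an additional difficulty: upper bounds on distillation such as the relative entropy of entanglement and the Rains bound hold for SEP as well, so they cannot tell the classes apart.

The same relaxation has been studied for classical protocols. Prabhakaran and Prabhakaran~\cite{PP15} call a random variable a \emph{pseudotranscript} if its probability, given the inputs $x$ and $y$, factors as $\alpha(x)\beta(y)$. Every tiling of the input table by rectangles gives one. To analyze a pseudotranscript they slice its weights into rectangles, and treat separately the parts above and below a hyperbola $\alpha\beta=\theta$. A separable operation is the operator version of a pseudotranscript, and we use both ideas.

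\subparagraph*{States from Tiles.}
We pack the table $[d]\times[d]$ with random disjoint $2\times2$ tiles. We then choose a tile at random and store an ebit, or a secret bit, in a superposition of its cells. A separable operation can find the tile without disturbing the superposition. An LOCC protocol faces a dilemma. If its transcript says little about the cell, then random signs attached to the tiles cancel the contribution of the superposition. If the transcript says a lot, then it also tells apart the cells of the tile, and the superposition is destroyed.

\subparagraph*{Crossing the Hyperbola.}
The second half of the dilemma is false for pseudotranscripts, so its proof has to use interaction. In a protocol, the factors $\alpha$ and $\beta$ are martingales that move one at a time, and we may assume that they move in small steps. A tile that ends above the hyperbola must therefore have crossed it. We show that few tiles ever do.

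\subparagraph*{Results.}
We answer both questions in the negative.

\noindent$\bullet$ There is a state $\rho$ with $E_D^{\LOCC}(\rho)\le0.89<1=E_D^{\SEP}(\rho)$ (Theorem~\ref{thm:distill}). The difficulty here is that the parties can spend entanglement from some copies to find the tiles of others. We account for this as a change of measure that costs $O(1)$ bits per copy, and prove a direct sum inequality that tolerates such a change.

\noindent$\bullet$ The largest ratio between the SEP and LOCC distinguishability norms on $\mathbb C^d\otimes\mathbb C^d$ is $\sqrt d$, up to a factor $O(\log^4d)$ (Theorem~\ref{thm:norm}). The lower bound is attained by two mixtures of vectors from one orthonormal product basis.

Our constructions are probabilistic. We have not optimized the constant $0.89$ or the dimension of $\rho$.

\subsection{Related Work}

The ``domino'' basis of~\cite{BDF99} is built from a tiling, and the idea of refining a protocol into weak steps and stopping it midway comes from that paper. It was developed in~\cite{KKB11,CLMO13}. Other separations of LOCC from SEP include~\cite{CD09,CCL12}; see~\cite{CLMOW14} for an overview. For transformations of a bipartite pure state the two classes have the same power~\cite{GG08}.

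Distinguishability norms were introduced in~\cite{MWW09} to study data hiding~\cite{DLT02}. Chitambar and Hsieh~\cite{CH14} showed that the LOCC and SEP norms differ. Aubrun and Lancien~\cite{AL15} found unbounded gaps between other classes of measurements, and showed that the LOCC and SEP norms have the same order on random states. The largest ratio between the trace norm and the LOCC norm is of order $d$~\cite{LPW18}. Separable states can hide data~\cite{EW02}, but the standard proofs of hiding apply to separable measurements too.

On the classical side, finding a tile without revealing more is the privacy problem of Kushilevitz~\cite{Kus92}. Our direct sum inequality adapts the embedding of Braverman, Rao, Weinstein and Yehudayoff~\cite{BRWY13}, in which the parties reveal random overlapping sets of coordinates. Strong converses by change of measure are developed in~\cite{TW20}. Our treatment of the signs is the usual spectral bound on discrepancy.

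\section{Preliminaries}

Logarithms are to base 2, $H_2$ is the binary entropy, and $D(\cdot\|\cdot)$ is relative entropy.

An \emph{LOCC protocol} has finitely many rounds, in which the parties alternately make a local measurement with finitely many outcomes and announce the result. There is no bound on the number of rounds. A discarded system can be measured and the outcome announced. So we may assume that each transcript $m$ has a single Kraus operator $V_m\otimes W_m$. We write $A_m=V_m^\dagger V_m$ and $B_m=W_m^\dagger W_m$. A \emph{separable operation} is any trace-preserving map with product Kraus operators.

Let $\ket{\Phi_K}=K^{-1/2}\sum_{j}\ket{jj}$ be the maximally entangled state of rank $K$. For a class $\mathcal C$ of operations, $E_D^{\mathcal C}(\rho)$ is the supremum of the rates $R$ for which some $\Lambda_n\in\mathcal C$ achieve $\bra{\Phi_K}\Lambda_n(\rho^{\otimes n})\ket{\Phi_K}\to1$ with $K=\lceil2^{nR}\rceil$. For Hermitian $\Delta$, let
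\[
\|\Delta\|_{\mathcal C}=\sup\sum_m|\tr(E_m\Delta)|,
\]
where the supremum is over the measurements $\{E_m\}$ in $\mathcal C$. Two equally likely states are distinguished with optimal probability $\frac12+\frac14\|\rho_0-\rho_1\|_{\mathcal C}$.

Consider a classical private-coin protocol, and let $p$ be the joint law of independent uniform inputs $X,Y$ and the transcript $M$. Then
\begin{equation}\label{eq:factor}
p(m|x,y)=p(m)\,\alpha_m(x)\,\beta_m(y),
\end{equation}
where $\alpha_m$ and $\beta_m$ are nonnegative functions with average $1$. They are the posterior densities of $X$ and $Y$. An LOCC protocol run on basis states $\ket x\ket y$ is such a protocol, because a measurement by Alice splits her current operator $A$ into operators that sum to $A$, and likewise for Bob. In this case $\alpha_m(x)\propto\bra xA_m\ket x$ and $\beta_m(y)\propto\bra yB_m\ket y$.

We use two standard facts. For any event $E$, data processing gives
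\begin{equation}\label{eq:event}
q(E)\le\frac{D(q\|p)+1}{\log(1/p(E))}.
\end{equation}
Next, let $i$ be uniform in $[n]$, and let $J$ contain each $j\ne i$ independently with probability $\theta$. For every nondecreasing set function $g$,
\begin{equation}\label{eq:russo}
\int_0^1\E\,[g(J\cup\{i\})-g(J)]\,d\theta=\frac{g([n])-g(\emptyset)}n .
\end{equation}
To see this, add the elements of $[n]$ in a random order. In particular, for random variables $Z_1,\dots,Z_n,V$, the function $\theta\mapsto\E\,H(Z_i|Z_J,V)$ is nonincreasing and has integral $H(Z|V)/n$.

\section{Tile Systems and Transcripts}

\subparagraph*{Tile systems.}
A \emph{tile} is a tuple $t=(x_0,x_1,y_0,y_1)\in[d]^4$ with $x_0\ne x_1$ and $y_0\neq y_1$. It covers the four cells $\{x_0,x_1\}\times\{y_0,y_1\}$, and its \emph{diagonal cells} are $(x_0,y_0)$ and $(x_1,y_1)$. A \emph{tile system} is a set $\cT$ of $\tau$ disjoint tiles with signs $s_t\in\{\pm1\}$. For $S_1,\dots,S_4\subseteq[d]$, let $\nu(S_1,\dots,S_4)$ be the number of tiles in $S_1\times\dots\times S_4$. An \emph{arc} of a graph is an ordered pair of adjacent vertices.

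\begin{lemma}\label{lem:tiles}
Let $d$ be large and $2\le L\le d$. Let $\Gamma$ be a simple $k$-regular graph on $[d]$ whose nontrivial eigenvalues have absolute value at most $k/L$. There is a tile system, with $(x_0,x_1)$ and $(y_0,y_1)$ arcs of $\Gamma$ for every tile, that has the following properties.
\begin{enumerate}
\item[(a)] $\tau\ge d^2/200$.
\item[(b)] For all sets $S_j$, with densities $\sigma_j=|S_j|/d$, we have $\nu(S_1,\dots,S_4)\le d^2(\sigma_1\sigma_2\sigma_3\sigma_4+6/L)$.
\item[(c)] For all functions $g_j:[d]\to[-1,1]$ supported on $S_j$,
\[\Big|\sum_{t\in\cT}s_t\,g_1(x_0)g_2(x_1)g_3(y_0)g_4(y_1)\Big|\le4\sqrt{d\,\nu(S_1,\dots,S_4)}.\]
\item[(d)] Let $N$ be the matrix indexed by arcs that has $s_t$ in positions $((x_0,x_1),(y_0,y_1))$ and $((x_1,x_0),(y_1,y_0))$ for each tile $t$, and zeros elsewhere. Then $\|N\|=O(\sqrt{dk})$.
\end{enumerate}
\end{lemma}

The proof is a routine random construction, given in Appendix~\ref{app:tiles}.

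\subparagraph*{Heavy and light tiles.}
The \emph{level} of a number $a\ge0$ is $\lev(a)=\lceil\log\max(a,1)\rceil$. Put $h=\lceil\log L\rceil$. Given densities $\alpha$ and $\beta$, a tile is \emph{heavy} if the levels of $\alpha(x_0),\alpha(x_1),\beta(y_0),\beta(y_1)$ sum to at least $h$, and \emph{light} otherwise. Its \emph{overlap} is
\[
f_t(\alpha,\beta)=\sqrt{\alpha(x_0)\alpha(x_1)\beta(y_0)\beta(y_1)}.
\]
By~\eqref{eq:factor}, $p(m)f_t(\alpha_m,\beta_m)$ is the geometric mean of the probabilities of $m$ on the two diagonal cells. The next lemma says that heavy tiles retain almost no overlap.

\begin{lemma}\label{lem:cross}
If $\cT$ satisfies (b), then every classical protocol on $[d]\times[d]$ satisfies
\[
\frac1{d^2}\sum_mp(m)\sum_{t\text{ heavy at }m}f_t(\alpha_m,\beta_m)\le\eta:=\frac{c\,h^3}{\sqrt L},
\]
where $c$ is an absolute constant.
\end{lemma}

\begin{proof}
Send the messages bit by bit. The densities form a bounded martingale that starts at $(1,1)$, and each bit changes only one of them. Suppose that a bit moves $\alpha$ to $\alpha'$ or $\alpha''$. Replace this move by a nearest-neighbor martingale walk on a finite grid in the segment $[\alpha',\alpha'']$. The grid contains $\alpha$ and has spacing at most $1$ in the supremum norm, and the walk is absorbed at the endpoints. Do the same for $\beta$. The resulting martingale $(\alpha^{(r)},\beta^{(r)})$ terminates almost surely and has the same final law. In one step, each level increases by at most $1$.

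Since $f_t$ is concave in $\alpha$ and in $\beta$ separately, $f_t(\alpha^{(r)},\beta^{(r)})$ is a supermartingale. Say that $t$ \emph{crosses} if it is heavy at some time. At the first such time its levels sum to at most $h+1$, so its overlap is at most $2^{(h+1)/2}\le2\sqrt L$. By optional stopping, the left side of the lemma is at most
\begin{equation}\label{eq:stop}
2\sqrt L\cdot d^{-2}\,\E[\text{number of tiles that cross}].
\end{equation}

Let $S_i$ be the set of $x$ for which $\alpha^{(r)}(x)$ has level at least $i$ at some time. Define $S_i'$ in the same way from $\beta$. We use the following claim, proved below.

\begin{claim}\label{clm:max}
The density $\sigma$ of $S_i$, or of $S'_i$, satisfies $\E\,\sigma^4=O(2^{-4i})$.
\end{claim}

A tile that crosses lies in $S_{i_1}\times S_{i_2}\times S'_{i_3}\times S'_{i_4}$ for some $i_1+\dots+i_4=h$. There are at most $(h+1)^3$ such tuples. By (b), H\"older's inequality and Claim~\ref{clm:max}, each product set contains $O(d^2(2^{-h}+1/L))=O(d^2/L)$ tiles in expectation. Substituting in~\eqref{eq:stop} proves the lemma.
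\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:max}]
The case $i=0$ is trivial, so put $\theta=2^{i-1}\ge1$. At any stopping time, $\alpha$ has average $1$. By the maximal inequality, the conditional expectation of the fraction of $x$ that exceed $\theta$ at that time or later is at most $1/\theta$. Apply this at the first time when more than a fraction $2j/\theta$ of the $x$ have exceeded $\theta$. Markov's inequality gives
\[\Pr[\sigma>2(j+1)/\theta]\le\tfrac12\Pr[\sigma>2j/\theta].\]
Hence $\Pr[\sigma>2j/\theta]\le2^{-j}$ for all integers $j\ge0$, and the claim follows.
\end{proof}

\section{LOCC Distills Less Than Separable Operations}

\begin{theorem}\label{thm:distill}
There are a dimension $d$, a state $\rho$ on $\mathbb C^d\otimes\mathbb C^d$ and a constant $C$ such that $E_D^{\SEP}(\rho)=1$, and every LOCC protocol $\Lambda$ satisfies, for all $n$ and $K$,
\[
\bra{\Phi_K}\Lambda(\rho^{\otimes n})\ket{\Phi_K}\le C\,2^{0.89n}/K .
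\]
In particular, $E_D^{\LOCC}(\rho)\le0.89$.
\end{theorem}

The proof relies on a version of Lemma~\ref{lem:cross} for many copies. For $t\in\cT^n$ and $u\in\{0,1\}^n$, let $(x(t,u),y(t,u))$ be the input whose $j$th coordinate is diagonal cell number $u_j$ of the tile $t_j$. Call such inputs \emph{diagonal}. Because tiles are disjoint, a diagonal input $(X,Y)$ determines its pair $(T,U)$.

\begin{lemma}\label{lem:sum}
For all $B,\delta>0$ there is an $L$ such that the following holds for all sufficiently large $d$ and every tile system satisfying (b). Let $p$ be the law of a classical protocol on uniform inputs from $[d]^n\times[d]^n$. Let $q$ be any law of $(X,Y,M)$ that is supported on diagonal inputs and has $D(q\|p)\le Bn$. Then
\[
H_q(U|T,M)\le\frac{H_q(X,Y|M)}{2\log d}+\delta n .
\]
\end{lemma}

Thus a transcript that removes a given fraction of the entropy of the inputs must remove about the same fraction of the entropy of $U$. We first deduce the theorem.

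\begin{proof}[Proof of Theorem~\ref{thm:distill}]
Take $L$ from Lemma~\ref{lem:sum} with $B=8$ and $\delta=0.01$. For a suitable constant $k$ there are arbitrarily large $k$-regular graphs as in Lemma~\ref{lem:tiles}, for example the non-bipartite Ramanujan graphs of~\cite{LPS88}. Fix such a $k$, take $d$ large in terms of $k$ and $L$, and let $\cT$ be given by Lemma~\ref{lem:tiles}. Define
\[
\rho=\frac1\tau\sum_{t\in\cT}\ket{\psi_t}\bra{\psi_t},\qquad
\ket{\psi_t}=\frac{\ket{x_0y_0}+s_t\ket{x_1y_1}}{\sqrt2}.
\]
Consider the Kraus operators $(\ket0\bra{x_0}+s_t\ket1\bra{x_1})\otimes(\ket0\bra{y_0}+\ket1\bra{y_1})$, one for each tile, together with $\ket0\bra x\otimes\ket0\bra y$ for each uncovered cell. They form a separable operation that maps $\rho$ exactly to $\Phi_2$. No higher rate is possible, since separable operations do not increase Schmidt rank. So $E_D^{\SEP}(\rho)=1$.

Now fix an LOCC protocol on $n$ copies, with fidelity $F$. Let $a_x,b_y\in\mathbb C^K$ be the columns of $V_m$ and $W_m$, with each matrix rescaled so that $\|a_x\|^2=\alpha_m(x)$ and $\|b_y\|^2=\beta_m(y)$. We suppress their dependence on $m$. Writing $a\cdot b=\sum_ja(j)b(j)$, we have
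\[\bra{\Phi_K}V_m\otimes W_m\ket{xy}=\sqrt{p(m)/K}\;a_x\cdot b_y .\]
Put $s(t,u)=\prod_{j:u_j=1}s_{t_j}$. Then
\begin{equation}\label{eq:fid}
KF=\sum_m\frac{p(m)}{(2\tau)^n}\sum_{t\in\cT^n}\Big|\sum_us(t,u)\;a_{x(t,u)}\cdot b_{y(t,u)}\Big|^2 .
\end{equation}

Let $w=\lfloor\frac n4\log d\rfloor$. For each $m$ we partition the inputs into the region above a hyperbola and $w+1$ rectangles below it:
\begin{align*}
P_*&=\{(x,y):\lev\alpha_m(x)+\lev\beta_m(y)>w\},\\
P_i&=\{x:\lev\alpha_m(x)=i\}\times\{y:\lev\beta_m(y)\le w-i\},\qquad0\le i\le w .
\end{align*}
Let $Z_*$ and $Z_i$ be the values of~\eqref{eq:fid} when the inner sum is restricted to the inputs in $P_*$ and in $P_i$, respectively.

\begin{claim}\label{clm:above}
$Z_*\le2^{0.885n+1}$.
\end{claim}
\begin{claim}\label{clm:below}
$Z_i\le2^{0.83n}+1$ for every $i$.
\end{claim}

By the triangle inequality in $\ell_2$, we have $\sqrt{KF}\le\sqrt{Z_*}+\sum_i\sqrt{Z_i}$. Since $w=O(n\log d)$, the two claims give the theorem.
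\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:above}]
Let $\hat p(t,u,m)$ be the law of the protocol on a uniform diagonal input. Put $z(t,m)=\sum_u\sqrt{\hat p(t,u,m)}$, where the sum is over those $u$ whose input lies in $P_*$. Since $|a_x\cdot b_y|^2\le\alpha_m(x)\beta_m(y)$, we have $Z_*\le Z:=\sum_{t,m}z(t,m)^2$. We may assume that $Z\ge1$.

Define a law supported on $P_*$ by $q(t,m)=z(t,m)^2/Z$ and $q(u|t,m)=\sqrt{\hat p(t,u,m)}/z(t,m)$. On its support, $q/\hat p=1/(Z\,q(u|t,m))$. Therefore
\[
D(q\|\hat p)=H_q(U|T,M)-\log Z .
\]
This shows both that $\log Z\le H_q(U|T,M)$ and that $D(q\|\hat p)\le n$. By (a),
\[D(q\|p)=D(q\|\hat p)+n\log(d^2/2\tau)\le8n .\]

To bound $H_q(X,Y|M)$, compare $q(\cdot|m)$ with the distribution $(1+\alpha_m(x))(1+\beta_m(y))/(4d^{2n})$. On $P_*$ this is at least $2^{w-4}/d^{2n}$, so $H_q(X,Y|M)\le2n\log d-w+4$. Lemma~\ref{lem:sum} now gives $\log Z\le(\frac78+0.01)n+1$.
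\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:below}]
Expand the square in~\eqref{eq:fid} as a sum over pairs $u,u'$. Write $Z_i=\sum_{S\subseteq[n]}Z_{i,S}$, according to the set $S$ on which $u$ and $u'$ differ. For any two inputs, $\sum_m\sqrt{p(m|x,y)p(m|x',y')}\le1$. Hence $|Z_{i,S}|\le1$. The sets with $|S|<0.26n$ therefore contribute at most $2^{H_2(0.26)n}\le2^{0.83n}$.

For larger sets we use the signs. Fix $m$ and $S$. Let $e$ range over the pairs $(x,x')$ that agree outside $S$ and form an arc in each coordinate of $S$. Let $e'$ range over such pairs $(y,y')$. Put $\xi_e=a_x\otimes\overline{a_{x'}}$ if $x$ and $x'$ are both rows of $P_i$, and $\xi_e=0$ otherwise. Define $\zeta_{e'}$ in the same way from the columns. Then
\[
\sum_e\|\xi_e\|^2\le2^ik^{|S|}d^n,\qquad\sum_{e'}\|\zeta_{e'}\|^2\le2^{w-i}k^{|S|}d^n .
\]
Let $N_0$ be the $d\times d$ indicator matrix of the diagonal cells, so that $\|N_0\|\le d$. Let $N_S$ be the tensor product of $N$ on the coordinates in $S$ and $N_0$ on the others. Since $s(t,u)s(t,u')=\prod_{j\in S}s_{t_j}$, the contribution of $m$ to $Z_{i,S}$ is
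\[p(m)(2\tau)^{-n}\sum_{e,e'}N_S(e,e')\;\xi_e\cdot\zeta_{e'} .\]
The sum is at most $\|N_S\|(\sum\|\xi_e\|^2)^{1/2}(\sum\|\zeta_{e'}\|^2)^{1/2}$ in absolute value. By (a) and (d),
\[
|Z_{i,S}|\le\Big(\frac{d^2}{2\tau}\Big)^n2^{w/2}\Big(\frac{k\|N\|}d\Big)^{|S|}
\le100^n\,d^{\,n/8}\Big(\frac{O(k^{3/2})}{\sqrt d}\Big)^{|S|}.
\]
As $0.26/2>1/8$, this is at most $2^{-n}$ whenever $|S|\ge0.26n$, provided that $d$ is large in terms of $k$. These sets contribute at most $1$ in total.
\end{proof}

It remains to prove Lemma~\ref{lem:sum}. We begin with a single copy.

\begin{claim}\label{clm:one}
Let $n=1$, let $q$ be supported on diagonal inputs, and let $D(q\|p)\le B'$. Suppose that $\eta<1$ and $\epsilon:=(B'+1)/\log(1/\eta)\le\frac12$. Then
\[
H_q(U|T,M)\le\frac{H_q(X,Y|M)+B'+\log L}{2\log d}+H_2(\epsilon).
\]
\end{claim}

\begin{proof}
Let $E$ be the event that the input is a diagonal cell of a tile that is heavy at $M$, and is the cell on which $M$ is less likely, with ties broken in a fixed way. A minimum is at most a geometric mean, so $p(E)\le\eta$ by Lemma~\ref{lem:cross}. By~\eqref{eq:event}, $q(E)\le\epsilon$. If $T$ is heavy at $M$, then $U$ is determined by $T$, $M$ and the indicator of $E$. Hence
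\[H_q(U|T,M)\le H_2(\epsilon)+q(T\text{ is light}).\]
If $T$ is light, then $p(X,Y|M)\le L/d^2$. Consequently
\[
q(T\text{ is light})\,(2\log d-\log L)\le\E_q\log\frac1{p(X,Y|M)}\le H_q(X,Y|M)+B'.
\]
The two inequalities give the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
All entropies and informations below are taken under $q$. Fix $\gamma=\min(\delta,1)/30$. Independently choose a uniform $i\in[n]$, a uniform $\theta\in[0,1-5\gamma]$, and uniform $\mu_A,\mu_B\in[\gamma,2\gamma]$. Let $J,J_A,J_B$ be independent subsets of $[n]\setminus\{i\}$ that contain each element independently, with probabilities $\theta,\mu_A,\mu_B$ respectively. Put
\[
G_A=J\cup J_A,\qquad G_B=J\cup J_B,\qquad R=(i,G_A,G_B,X_{G_A},Y_{G_B}).
\]
Given the parameters, $G_A\cup G_B$ contains each $j\neq i$ independently, with a probability at most $\theta+4\gamma\le1-\gamma$.

Let $q_1$ be the law of $(X_i,Y_i,(R,M))$. Define a protocol $p_1$ on uniform inputs from $[d]\times[d]$ as follows. First $R$ is announced, drawn from its law under $q_1$ independently of the inputs. Then Alice draws each of her messages $M_r$ from $q_1(M_r|X_i,R,M_{<r})$, and Bob draws his from $q_1(M_r|Y_i,R,M_{<r})$. By the chain rule,
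\begin{align}
D(q_1\|p_1)={}&\big(2\log d-H(X_i,Y_i|R)\big)+\sum_{r\text{ Alice's}}I(M_r;Y_i|X_i,R,M_{<r})\notag\\
&+\sum_{r\text{ Bob's}}I(M_r;X_i|Y_i,R,M_{<r}).\label{eq:three}
\end{align}
We show that each of the three terms is at most $B/\gamma^3$.

For the first term, consider $2\log d-\E\,H(X_i,Y_i|X_G,Y_G)$ as a function of the density of a random set $G\subseteq[n]\setminus\{i\}$. It is nonnegative and nondecreasing. By~\eqref{eq:russo}, its integral is $D(q_{XY}\|p_{XY})/n\le B$. So its value at $1-\gamma$ is at most $B/\gamma$, and this value bounds the first term.

For the second term, define for $G,G'\subseteq[n]$
\[
g_G(G')=\sum_{r\text{ Alice's}}I(M_r;Y_{G'}|X_G,M_{<r}).
\]
This is nondecreasing in $G'$. Under $p$ the inputs are independent given $M_{<r}$, so for Alice's messages $p(M_r|X_G,Y,M_{<r})$ does not depend on $Y$. Therefore
\[
g_G([n])\le\sum_{r\text{ Alice's}}\E_q\,D\big(q(M_r|X_G,Y,M_{<r})\,\|\,p(M_r|X_G,Y,M_{<r})\big)\le D(q\|p)\le Bn .
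\]
The last step uses the chain rule for the marginals on $(X_G,Y,M)$. The second term of~\eqref{eq:three} equals
\[\E\big[g_{G_A\cup\{i\}}(G_B\cup\{i\})-g_{G_A\cup\{i\}}(G_B)\big].\]
Let $\tilde J$ and $\tilde J_A$ be drawn like $J$ and $J_A$, but from all of $[n]$, and put $\tilde G=\tilde J\cup\tilde J_A$. Conditioned on $i\in\tilde J_A\setminus\tilde J$, the pair $(\tilde J,\tilde G)$ has the law of $(J,G_A\cup\{i\})$. Given the parameters, this event has probability $(1-\theta)\mu_A\ge\gamma^2$. The increments of $g$ are nonnegative, so the second term is at most
\[
\gamma^{-2}\,\E\big[g_{\tilde G}(\tilde J\cup J_B\cup\{i\})-g_{\tilde G}(\tilde J\cup J_B)\big].
\]
Here $(\tilde J,\tilde G)$ is independent of $(i,J_B,\mu_B)$. Fix it, and apply~\eqref{eq:russo} to the function $G'\mapsto g_{\tilde G}(\tilde J\cup G')$. Since $\mu_B$ is uniform on an interval of length $\gamma$, the expectation is at most $B/\gamma$. This bounds the second term, and the third is symmetric. So $D(q_1\|p_1)\le B':=3B/\gamma^3$.

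We next compare the entropies of $q_1$ with those of $q$. Let $\varphi(\theta')=\E\,H(U_i|U_G,T,M)$, where $G\subseteq[n]\setminus\{i\}$ has density $\theta'$. This function is nonincreasing, takes values in $[0,1]$, and has integral $H(U|T,M)/n$. The variables $T_i$, $X_{G_A}$ and $Y_{G_B}$ are determined by $T$ and $U_{G_A\cup G_B}$. Hence
\[
H(U_i|T_i,R,M)\ge\E\,\varphi(\theta+4\gamma)\ge\int_{4\gamma}^{1-\gamma}\varphi\ge\frac{H(U|T,M)}n-5\gamma .
\]
Both $G_A$ and $G_B$ contain $J$, so~\eqref{eq:russo} also gives
\[
H(X_i,Y_i|R,M)\le\E\,H(X_i,Y_i|X_J,Y_J,M)\le\frac{H(X,Y|M)}{(1-5\gamma)n}\le\frac{H(X,Y|M)}n+20\gamma\log d .
\]
Applying Claim~\ref{clm:one} to $q_1$ and $p_1$, we obtain
\[
\frac{H(U|T,M)}n\le\frac{H(X,Y|M)}{2n\log d}+15\gamma+H_2(\epsilon)+\frac{B'+\log L}{2\log d}.
\]
We have $15\gamma\le\delta/2$. Since $\eta\to0$ as $L\to\infty$, we can choose $L$ so that Claim~\ref{clm:one} applies and $H_2(\epsilon)\le\delta/4$. The last term is at most $\delta/4$ for all large $d$.
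\end{proof}

\section{The Gap in Distinguishability Is $\sqrt d$}

\begin{theorem}\label{thm:norm}
\begin{enumerate}
\item[(i)] For every large $d$ there is an orthonormal product basis of $\mathbb C^d\otimes\mathbb C^d$, with two disjoint subsets whose uniform mixtures $\rho_0,\rho_1$ satisfy
\[\|\rho_0-\rho_1\|_{\SEP}=2,\qquad\|\rho_0-\rho_1\|_{\LOCC}=O\big(\log^4d/\sqrt d\big).\]
\item[(ii)] Every Hermitian $\Delta$ on $\mathbb C^d\otimes\mathbb C^d$ satisfies $\|\Delta\|_{\SEP}\le\sqrt{12d}\,\|\Delta\|_{\LOCC}$, even if LOCC is restricted to one-way communication.
\end{enumerate}
\end{theorem}

Part (ii) follows from the noncommutative Khintchine inequality and is proved in Appendix~\ref{app:upper}. For part (i) we again separate heavy tiles from light ones.

\begin{proof}[Proof of (i)]
Apply Lemma~\ref{lem:tiles} to the complete graph, with $L=d-1$. The basis consists of $\ket x\ket y$ for the uncovered cells, and of the four vectors
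\[\tfrac12(\ket{x_0}+\kappa\ket{x_1})\otimes(\ket{y_0}+\kappa'\ket{y_1}),\qquad\kappa,\kappa'\in\{\pm1\},\]
for each tile $t$. Let $\rho_0$ be the uniform mixture of the tile vectors with $\kappa\kappa'=s_t$, and $\rho_1$ the uniform mixture of the other tile vectors. Measuring in the basis is separable and distinguishes them perfectly. With $X_{ab}=\ket a\bra b+\ket b\bra a$,
\[
\rho_0-\rho_1=\frac1{2\tau}\sum_ts_t\,X_{x_0x_1}\otimes X_{y_0y_1}.
\]

Fix an LOCC measurement. Letting both parties finish with a measurement in a basis cannot decrease the bias, so we may assume that $A_m$ and $B_m$ have rank one. Then $A_m\otimes B_m=p(m)\,aa^\dagger\otimes bb^\dagger$, where $|a_x|^2=\alpha_m(x)$ and $|b_y|^2=\beta_m(y)$. We must bound
\begin{equation}\label{eq:bias}
\frac2\tau\sum_mp(m)\Big|\sum_ts_t\operatorname{Re}(\overline{a_{x_0}}a_{x_1})\operatorname{Re}(\overline{b_{y_0}}b_{y_1})\Big| .
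\end{equation}
By (a) and Lemma~\ref{lem:cross}, the heavy tiles contribute $O(\log^3d/\sqrt d)$.

For each $m$, group the light tiles by their four levels. There are at most $h^4$ groups. Fix one, and let $\ell$ be the sum of its levels, so that $2^\ell<L$. The group consists of all tiles in a product of four level sets. A set of level $i$ has density at most $2^{1-i}$. By (b), the group has at most $22d^22^{-\ell}$ tiles. Separating real and imaginary parts writes its sum in~\eqref{eq:bias} as four sums of the form in (c), each scaled by $2^{\ell/2}$. Each of these is at most
\[2^{\ell/2}\cdot4\sqrt{22\,d^3\,2^{-\ell}}=O(d^{3/2}).\]
So the light tiles contribute $O(h^4d^{3/2}/\tau)=O(\log^4d/\sqrt d)$.
\end{proof}

\section{Extensions}

Our bounds do not depend on the number of rounds. By continuity, they also hold for limits of LOCC protocols. The additive gap in distillable entanglement is unbounded, since $\rho^{\otimes j}$ has rate $j$ under SEP and at most $0.89j$ under LOCC. Any upper bound on distillation that is also valid for SEP is at least $1$ on $\rho$. So no such bound, regularized or not, equals $E_D^{\LOCC}$ on all states.

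We do not know whether the \emph{ratio} $E_D^{\SEP}/E_D^{\LOCC}$ is unbounded. Our argument loses in Claim~\ref{clm:below}, because the signs of two copies cancel when they have the same tile. It would also be interesting to find explicit examples in small dimension, and to remove the logarithmic factor in Theorem~\ref{thm:norm}.

\appendix
\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:tiles}}\label{app:tiles}

Draw $\lfloor d^2/64\rfloor$ tiles independently, each from two independent uniform arcs of $\Gamma$. Delete every tile that overlaps another. Two tiles overlap with probability at most $(4/d)^2$, so a given tile is deleted with probability at most $1/4$. With probability at least $1/2$, at least half of the tiles remain. This gives (a).

Deleting tiles only helps (b), so we count before deletion. By the expander mixing lemma, a uniform arc lies in $S_1\times S_2$ with probability at most $\sigma_1\sigma_2+1/L$. So $\nu(S_1,\dots,S_4)$ is binomial, with mean at most
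\[\bar\nu=\frac{d^2}{64}\Big(\sigma_1\sigma_2\sigma_3\sigma_4+\frac3L\Big).\]
A binomial variable is at least $v$ with probability at most $2^{-v}$, whenever $v$ is at least six times its mean. Take $v=6\bar\nu+5d$ and a union bound over the $2^{4d}$ choices of sets. Since $L\le d$, this gives (b) except with probability $2^{-d}$.

Fix tiles satisfying (a) and (b), and choose the signs independently and uniformly. By multilinearity, it suffices to prove (c) when each $g_j$ takes values $\pm1$ on $S_j$. There are $3^{4d}$ such choices of sets and functions. By Hoeffding's inequality, each fails with probability at most $2e^{-8d}$, so all succeed with probability $1-o(1)$.

Finally, $N$ is the sum of two $dk\times dk$ matrices, one for each orientation of the tiles. Each has independent entries of mean zero and absolute value at most $1$. Such a matrix has norm $O(\sqrt{dk})$ with probability $1-o(1)$~\cite[Theorem~4.4.5]{Ver18}. This gives (d).\qed

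\subsection{Proof of Theorem~\ref{thm:norm}(ii)}\label{app:upper}

We use the noncommutative Khintchine inequality~\cite{LP91}, with the constant from~\cite{HM07}, in the following form obtained by duality. For matrices $C_j,F_j$ and independent uniform signs $v_j$,
\begin{equation}\label{eq:khin}
\Big|\sum_j\tr(C_jF_j^\dagger)\Big|\le\sqrt3\;\E\Big\|\sum_jv_jC_j\Big\|_1\cdot\max\Big(\Big\|\sum_jF_jF_j^\dagger\Big\|,\Big\|\sum_jF_j^\dagger F_j\Big\|\Big)^{1/2}.
\end{equation}

Fix a separable measurement $\{E_m\}$, and let $Q=\sum_m\operatorname{sgn}(\tr E_m\Delta)\,E_m$. The partial transposes of the $E_m$ also form a measurement. So both $Q$ and its partial transpose $Q'$ on Alice's side have norm at most $1$.

For vectors $u,v\in\mathbb C^d$, write $Q(u,v)=(\bra u\otimes I)Q(\ket v\otimes I)$, and similarly for other operators. Let $u,v\in\{\pm1\}^d$ be independent and uniform, and let $e_j$ be the standard basis vectors. Put $F_j=Q(u,e_j)=Q'(e_j,u)$ and $C_j=\Delta(u,e_j)$. Then
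\[
\sum_jF_jF_j^\dagger=(Q^2)(u,u),\qquad\sum_jF_j^\dagger F_j=(Q'^{\,2})(u,u),
\]
and both have norm at most $\|u\|^2=d$. Moreover, $\E_u\sum_j\tr(C_jF_j^\dagger)=\tr(\Delta Q)$. So~\eqref{eq:khin} gives
\[\tr(\Delta Q)\le\sqrt{3d}\;\E\|\Delta(u,v)\|_1 .\]

Let $a=u+\omega v$, where $\omega$ is a uniform fourth root of unity. Since $\E\,aa^\dagger=2I$, the operators $aa^\dagger/2$, weighted by their probabilities, form a measurement. Alice performs it and announces the outcome, and Bob measures in an eigenbasis of $\Delta(a,a)$. This achieves the value $\frac12\E\|\Delta(a,a)\|_1$. As $\E_\omega[\bar\omega\,\Delta(a,a)]=\Delta(u,v)$, the value is at least
\[\tfrac12\,\E\|\Delta(u,v)\|_1\ge\tr(\Delta Q)/\sqrt{12d}.\]
Taking the supremum over separable measurements completes the proof.\qed

\end{document}
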